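# The Müntz–Szász theorem on plane continua

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a system of complex exponentials is incomplete on every plane continuum exactly when the reciprocals of its exponents are absolutely summable. This follows from an inequality that bounds exponential polynomials, with arbitrary complex exponents, inside the convex hull of the continuum.

## 1. Introduction

Let $K\subset\mathbb C$ be a continuum, that is, a compact connected set with more than one point. A sequence $\Lambda\subset\mathbb C$ is called *spanning* on $K$ when the exponentials $e^{\lambda s}$, $\lambda\in\Lambda$, generate a dense subspace of $C(K)$. Repeated exponents are dealt with in Section 2.

The notion goes back to Müntz and Szász: a set of positive integers is spanning on a real segment if and only if the sum of its reciprocals diverges. One half of this theorem holds for all complex exponents. If
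$$\sum_{\lambda\in\Lambda}\frac1{1+|\lambda|}<\infty,\tag{1}$$
then $\Lambda$ is not spanning on any segment (see [LK]).

The Müntz–Szász problem for arcs asks whether the segment can be replaced by an arbitrary arc (see [Ko], [Si]). Malliavin and Siddiqi [MS], and Korevaar, treated analytic arcs. Korevaar and Zeinstra [KZ], [Ze] reached arcs of bounded slope, for positive exponents. On general arcs the known results, such as those of Korevaar and Dixon [KD] and Berndtsson [Be], need additional regularity of the exponents.

We prove that (1) alone is enough, for all complex exponents and all continua, rectifiable or not (Theorem 1). The reason is a maximum principle: under (1), a sum of exponentials that is bounded on $K$ is bounded inside the convex hull of $K$ (Theorem 2). The bound is uniform over all continua through the vertices of a given polygon. For continua through only two given points, even the distance from an exponential to the span may tend to zero (Remark 4). We do not describe the spanning sequences of one fixed continuum.

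The use of a Blaschke product in Section 5.1 was suggested by the work of Massaneda, Ortega-Cerdà and Ounaïes [MOO] on interpolation in $\hat{\mathcal E}'(\mathbb R)$. They split a sequence according to the geometry of the weight, and control the Blaschke product of each non-real piece by its Poisson balayage. The density of that balayage is the length of support which the piece requires. We split $\Lambda$ along the normal angles of a polygon, and control each piece by a density that majorizes, up to a constant, its balayage onto the sides of an angle. This density depends on the frequency and is summable over dyadic scales. It measures the length of curve which each range of frequencies requires. We also use Leont'ev's interpolating function [Le], and a count of dyadic levels in the spirit of Domar [Do].

Section 2 contains the definitions and the statements. Necessity is proved in Section 3. Section 4 reduces sufficiency to exponents lying in an angle, and Section 5 treats that case.

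Throughout, $D(p,r)$ is an open disk, and $C,c$ are positive constants that may vary from line to line.

## 2. Preliminaries

Sequences may have repetitions. Let $\mathcal E(\Lambda)$ be the linear span of the functions $s^je^{\lambda s}$, where $\lambda$ occurs more than $j$ times in $\Lambda$.

**Definition.** $\Lambda$ is *spanning* on $K$ if $\mathcal E(\Lambda)$ is dense in $C(K)$. The *spectrum* of an exponential polynomial $F$ is the smallest sequence $\Lambda$ with $F\in\mathcal E(\Lambda)$.

The Borel transform $R_q(z)=\sum_{j\ge0}F^{(j)}(q)z^{-j-1}$ is a rational function whose poles form the spectrum. The part of $F$ with exponents inside a contour $\Gamma$ is
$$\frac1{2\pi i}\int_\Gamma R_q(z)e^{z(s-q)}\,dz.\tag{2}$$

We use two facts from potential theory (see [Ra, Chapter 4]). The first is the *two-constants theorem*. If $g\ge0$ is superharmonic in a domain and $g\ge1$ on a disk, then $g\ge c$ on a given compact subset, where $c$ depends only on the shape of the configuration. The second is a consequence of Beurling's projection theorem.

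**Theorem A.** *Let $\gamma$ be a path that contains $b$ and leaves $D(b,r)$, and let $U$ be a component of $D(b,r)\setminus\gamma$. If $F$ is entire, $|F|\le1$ on $\gamma$ and $|F|\le e^A$ on $U$, with $A\geq 0$, then*
$$\log|F(s)|\le2A\sqrt{|s-b|/r},\qquad s\in U.$$

Our results are the following.

**Theorem 1.** *A sequence $\Lambda\subset\mathbb C$ is spanning on no continuum if and only if it satisfies (1).*

**Theorem 2.** *Let $P$ be a convex polygon and let $Q$ be a compact subset of its interior. There are $\delta,C>0$ such that*
$$\max_Q|F|\le e^{Cy}\max_K|F|$$
*for every continuum $K$ containing the vertices of $P$, every $y\ge1$, and every exponential polynomial $F$ whose spectrum satisfies*
$$\sum\frac1{y+|\lambda|}\le\delta.$$

Every compact subset of the interior of the convex hull of $K$ lies inside a polygon with vertices in $K$. The last condition holds for $y\ge n/\delta$ when the spectrum has $n$ terms. Under (1) it holds for a single $y$ and all $F\in\mathcal E(\Lambda)$. This gives:

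**Corollary 3.** *Let $K$ be a continuum not contained in a line, and let $\Omega$ be the interior of its convex hull.*

(a) *For each compact $Q\subset\Omega$ there is $C$ such that $\max_Q|F|\le C^n\max_K|F|$ whenever the spectrum of $F$ has $n$ terms.*

(b) *Under (1), a sequence in $\mathcal E(\Lambda)$ that converges uniformly on $K$ converges locally uniformly in $\Omega$.*

Part (a) is an inequality of Turán type. Unlike the Turán–Nazarov inequality on an interval [Na], it has no factor depending on the exponents.

**Remark 4.** Assume (1) and $0\notin\Lambda$. The argument at the start of Section 4 shows that the distance in $C(K)$ from $1$ to $\mathcal E(\Lambda)$ is bounded below, uniformly over all continua through three given non-collinear points. Two points do not suffice.

Indeed, let $\Gamma\ni1$ be a Jordan curve of infinite length around $0$. By a theorem of Wermer (see [HL, Problem 7.18]), the powers $z^n$, $n\ne0$, span $C(\Gamma)$. Choose
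$$P_j=\sum_{0<|n|\le n_j}c_{j,n}z^n\quad\text{with}\quad|1-P_j|\le1/j\ \text{ on }\Gamma,$$
and put $N_j=2^jn_j$. The numbers $nN_j$, $0<|n|\le n_j$, $j\geq1$, satisfy (1). Lifting $N_j$ turns of $\Gamma$ by the map $e^{N_js}$ gives an arc from $0$ to $2\pi i$ on which $|1-P_j(e^{N_js})|\le1/j$.

## 3. Necessary condition

Suppose that $\Lambda$ is spanning neither on $[-1,1]$ nor on $[-i,i]$. Some nonzero measure on $[-1,1]$ has a Laplace transform $f$ that vanishes on $\Lambda$. In particular $\Lambda$ has finitely many terms in each disk.

The functions $e^{\mp z}f(z)$ are bounded in the half-planes $\pm\operatorname{Re}z>0$. The Blaschke condition gives $\sum|\operatorname{Re}\lambda|/(1+|\lambda|^2)<\infty$. The other segment gives the same with $\operatorname{Im}\lambda$, and (1) follows.

## 4. Sufficient condition

We first deduce Theorem 1 from Theorem 2. Assume (1). Multiplying by an exponential, we may suppose that $0\notin\Lambda$.

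If $K$ is a segment, say $[-1,1]$, the argument is classical. The function $\omega(x)=\sum\log(1+x^2/|\lambda|^2)$ increases, and $\int_1^\infty\omega(x)x^{-2}dx<\infty$. By the theorem of Paley–Wiener and Ingham (see [LK]), some nonzero continuous function supported in $[-1,1]$ has a Laplace transform with $f(ix)=O(e^{-\omega(|x|)}/(1+x^2))$. Then $f(z)\prod(1-z^2/\lambda^2)$ is the transform of a nonzero measure on $[-1,1]$ that annihilates $\mathcal E(\Lambda)$.

Otherwise, suppose that $F_k\in\mathcal E(\Lambda)$ and $F_k\to1$ on $K$. By Theorem 2, applied to $F_k-1$, we have $F_k\to1$ on a disk. The function $L(z)=\prod(1-z/\lambda)$ has exponential type zero, so $L(\partial)$ acts continuously on holomorphic functions in that disk. This is impossible, because $L(\partial)F_k=0$ and $L(\partial)1=1$.

The proof of Theorem 2 uses Leont'ev's estimate.

**Lemma 5.** *Let $L$ be a polynomial with $L(\partial)F=0$ and $|L(z)|\le e^{B+\tau|z|}$. If $|F|\le e^A$ on $D(q,r)$ and $r\ge2e\tau$, then*
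$$|L(z)R_q(z)|\le r\,e^{A+B+e\tau|z|}.$$

*Proof.* The coefficients of $L$ satisfy $|l_k|\le e^B(e\tau)^k/k!$. Since $L(\partial)F=0$,
$$L(z)R_q(z)=\sum_{i,j\ge0}l_{i+j+1}z^iF^{(j)}(q).$$
Now use $|F^{(j)}(q)|\le e^Aj!\,r^{-j}$ and $(i+j+1)!\ge i!\,j!$, and sum. ∎

The other ingredient is proved in Section 5.

**Proposition 6.** *Let $0<\alpha<\pi/2$. There are $\delta_0,C_0>0$ with the following property. Let $\gamma\subset\overline D(0,d)$ be a path from $0$ to $\partial D(0,d)$. If the spectrum of $F$ lies in $\{z\ne0:|\arg z|\le\alpha\}$ and $\sum1/|\lambda|\le\delta_0d$, then*
$$|F|\le C_0\max_\gamma|F|\quad\text{on }D(-C_0d,d).$$

*Proof of Theorem 2.* The open set $\{|F|<2\max_K|F|\}$ contains a path through all the vertices $p_j$ of $P$. So we may assume that $K$ is a path and that $|F|\le1$ on $K$.

The normal angle $\{z:\operatorname{Re}z(p_j-p_k)\ge0\text{ for all }k\}$ has opening less than $\pi$. Choose $\alpha<\pi/2$ and unit vectors $\zeta_j$ so that its directions are interior to
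$$N_j=\{z:|\arg(z/\zeta_j)|\le\alpha\}.$$
By compactness there are $\phi,c_1>0$ such that every closed angle $\Sigma$ with vertex $0$ and opening at most $\phi$ satisfies:

(i) if $\Sigma\not\subset N_j$, then $\operatorname{Re}z(p_j-p_k)\le-2c_1|z|$ on $\Sigma$ for some $k$;

(ii) if $s\in Q$, then $\operatorname{Re}z(s-p_k)\le-2c_1|z|$ on $\Sigma$ for some $k$.

Let $d\le1$ be smaller than the sides of $P$, with $(2C_0+1)d\le c_1$. Put
$$q_j=p_j-C_0d\bar\zeta_j,\qquad A=\max_j\sup_{D(q_j,d)}\log^+|F|,\qquad Y=\max\{y,\,C_1(A+1)\}.$$
We fix $C_1$ first, then $d$, then $\delta$. The constants $C$ below do not depend on these three.

**Claim 7.** *For $\delta$ small, $F=F_0+\sum_\Sigma F_\Sigma$, where $\Sigma$ runs over at most $C$ angles of opening at most $\phi$. The summands correspond to a partition of the spectrum, with that of $F_0$ in $D(0,2Y)$ and that of $F_\Sigma$ in $\Sigma$. Moreover $|F_0|\le e^{A+CY}$ on $Q$, and*
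$$|F_\Sigma(s)|\le Ce^{A-c_1Y/2}$$
*whenever $\operatorname{Re}z(s-q_k)\le-c_1|z|$ on $\Sigma$ for some $k$.*

Assume the claim, and let $G_j=F-\sum_{\Sigma\not\subset N_j}F_\Sigma$. By (i), if $C_1$ is large, then $|F-G_j|\le1$ on $\overline D(p_j,(C_0+1)d)$.

Put $\sigma=3/\sin\alpha$ and consider $e^{\sigma Y\zeta_j(s-p_j)}G_j(s)$. Its exponents $\lambda+\sigma Y\zeta_j$ lie in $N_j$ and have modulus at least $c(Y+|\lambda|)$. The sum of their reciprocal moduli is therefore at most $C\delta\le\delta_0d$. On a piece of $K$ that runs from $p_j$ to $\partial D(p_j,d)$ inside this disk, the function is bounded by $2e^{\sigma Yd}$. Proposition 6, in the variable $\zeta_j(s-p_j)$, bounds it on $D(q_j,d)$. Hence
$$A\le C+\sigma(C_0+2)\,dY.$$

Fix $d$ so that $\sigma(C_0+2)dC_1\le1/2$. If $Y>y$, then $A\le C+(A+1)/2$, so $A$ is bounded. In either case $A$ and $Y$ are at most a constant times $y$. The claim and (ii) now give the required bound on $Q$.

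*Proof of the claim.* Let $L(z)=\prod(z-\lambda)/(Y+|\lambda|)$, over the spectrum of $F$. Then $|L(z)|\le e^{\delta|z|}$, and Lemma 5 gives $|L(z)R_{q_k}(z)|\le e^{A+e\delta|z|}$.

Let $|z|\ge Y$. Considering separately $|\lambda|\ge2|z|$ and $|\lambda|<2|z|$, we find
$$\log\frac{Y+|\lambda|}{|z-\lambda|}\le\frac{6|z|}{Y+|\lambda|}\Big(1+\log^+\frac{|z|}{|z-\lambda|}\Big).$$
Here $|z-\lambda|$ is at least $|z|\,|\sin(\arg z-\arg\lambda)|$, and at least $\big||z|-|\lambda|\big|$.

Averaging over $\arg z$, we find a ray in each arc of directions of length $\phi/2$ on which $\log|L(z)|\ge-C\delta|z|$ for $|z|\ge Y$. Averaging over $|z|$, we find a circle of radius in $[Y,2Y]$ with the same property.

Define $F_0$ by integrating (2) over this circle. Define $F_\Sigma$ by integrating over the boundary of the region outside the circle between two consecutive rays. On these contours $|R_{q_k}(z)|\le e^{A+C\delta|z|}$, and both estimates follow when $C\delta\le c_1/4$. ∎

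## 5. Exponents in an angle

We now prove Proposition 6. Put
$$\vartheta=\tfrac18(\pi/2-\alpha),\qquad\mathcal C=\{s:|\arg(-s)|\le3\vartheta\}.$$
The chord joining the endpoints of $\gamma$ makes an angle of at least $\vartheta/2$ with $\mathbb R$ or with $e^{i\vartheta}\mathbb R$. After an affine change of variable, with rotation $0$ or $\vartheta$, we may assume that:

- $\gamma$ meets both lines $\operatorname{Im}s=\pm1$, and $u:=\log|F|\le0$ on $\gamma$;
- the spectrum $\Lambda$ of $F$ lies in $|\arg z|\le\pi/2-7\vartheta$, and $\sum1/|\lambda|\le\delta$.

It suffices to bound $F$, in terms of $\alpha$ alone, on a cone $p+\mathcal C$ with $\operatorname{dist}(p,\gamma)\le1$.

We choose three parameters in this order: $\beta>1$ close to $1$, then $\eta$ small, then $\delta$ small. The constants $C,c$ depend only on $\alpha$.

### 5.1. Balayage

Let $\Sigma=\{|\arg z|<\pi/2-4\vartheta\}$ and $\kappa=\pi/(\pi-8\vartheta)\in(1,2)$. The Poisson balayage of the unit mass at $\lambda$ onto $\partial\Sigma$ has density comparable to $x^{-1}\min(x/|\lambda|,|\lambda|/x)^\kappa$ at points of modulus $x$. So the balayage of $\Lambda$ has density at most $Cw(x)/x$, where $1<\beta\le\kappa$ and
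$$w(x)=\sum_{\lambda\in\Lambda}\min\{(x/|\lambda|)^{1/2},(x/|\lambda|)^\beta\}.$$

For $a>0$ define the frequency $\nu(a)$ by $w(\nu(a))=a$, and the density $\varepsilon(a)=a/\nu(a)$. For $k\ge1$ we have $k^{1/2}w(x)\le w(kx)\le k^\beta w(x)$. Therefore
$$\nu(ka)\ge\sqrt k\,\nu(a),\qquad\varepsilon(a)/k\le\varepsilon(ka)\le k^{1-1/\beta}\varepsilon(a).\tag{3}$$
Integrating between consecutive values $\nu(2^k)$ gives
$$\sum_{k\ge0}\varepsilon(2^k)\le C\int_0^\infty\frac{w(x)}{x^2}\,dx\le\frac{C\delta}{\beta-1}.\tag{4}$$

The Blaschke product of $\Lambda$ in $\Sigma$ is $B(z)=\prod(z^\kappa-\lambda^\kappa)/(z^\kappa+\bar\lambda^\kappa)$. It satisfies
$$\log\frac1{|B(z)|}\le\sum\log\frac{|z|^\kappa+|\lambda|^\kappa}{\big||z|^\kappa-|\lambda|^\kappa\big|}.$$
The mean of the right side over $x\le|z|\le2x$ is at most $Cw(x)$. So we can fix $v(a)\in[\nu(a),2\nu(a)]$ such that
$$|B(z)|\ge e^{-Ca}\qquad\text{for }z\in\Sigma,\ |z|=v(a).$$
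For $G\in\mathcal E(\Lambda)$, let $G_a$ be the part of $G$ with exponents $|\lambda|<v(a)$, and let $G_\infty=G$.

**Lemma 8.** *Let $1\le a'\le a\le\infty$, and let $\bar\varepsilon$ be the supremum of $\varepsilon$ between $a'$ and $a$. Suppose that $G=G_a$ and $|G|\le e^M$ on $D(p,r)$, where $r\ge C_2\bar\varepsilon$ and $C_2=C_2(\alpha)$ is large. Then:*

(a) $\log|G|\le M+Ca'$ *on* $p+\mathcal C$;

(b) $\log|(G-G_{a'})(s)|\le M+Ca'-c\,\nu(a')|s-p|$ *for* $s\in p+\mathcal C$ *with* $|s-p|\ge\varepsilon(a')$;

(c) $\log|G_{a'}(s)|\le M+Ca'+2\nu(a')|s-p|$ *for all* $s$.

*Proof.* Take $p=0$, and let $R$ be the Borel transform of $G$ at $0$. Let $L(z)=\prod(1-z^2/\lambda^2)$, over the spectrum of $G$, and let $w_G\le w$ be the corresponding part of the sum $w$.

We have $w_G(x)\le a'+2\bar\varepsilon x$ for all $x$. This is clear for $x\le\nu(a)$. For $\nu(a)\le x\le2\nu(a)$, use $w(x)\le(x/\nu(a))^2a$. Beyond that point, $w_G$ is a multiple of $\sqrt x$.

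Comparing term by term, $\log|L(z)|\le Cw_G(|z|)$ everywhere, and $\log|L(z)|\ge-Cw_G(|z|)$ on the rays $\arg z=\pm(\pi/2-6\vartheta)$. By Lemma 5, on these rays
$$|R(z)|\le r\exp(M+Ca'+C\bar\varepsilon|z|).$$
Integrate (2) along them. For $|\arg(-s)|\le5\vartheta$ and $|s|\ge r$ we have $\operatorname{Re}zs\le-r|z|\sin\vartheta$. Hence $|G|\le e^{M+Ca'}$ on the whole cone $|\arg(-s)|\le5\vartheta$. This proves (a).

Next use the Laplace representation
$$R(z)=-\int_0^\infty G(-xe^{i\varphi})e^{zxe^{i\varphi}}e^{i\varphi}\,dx,\qquad\operatorname{Re}(ze^{i\varphi})<0,$$
with $\varphi=\pm5\vartheta$. It gives $|zR(z)|\le e^{M+Ca'}$ outside $\Sigma$. The function $zR(z)B(z)$ is holomorphic and bounded in $\Sigma$, so it obeys the same bound there. Thus $|zR(z)|\le e^{M+Ca'}$ also on the circle $|z|=v(a')$.

Integrating (2) over this circle gives (c). Integrating over the boundary of $\Sigma\cap\{|z|>v(a')\}$ gives (b), because $\operatorname{Re}zs\le-|z||s|\sin\vartheta$ for $z\in\overline\Sigma$ and $s\in\mathcal C$. ∎

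### 5.2. Choice of a point on the curve

We use the following form of the maximum principle.

**(E)** *Let $\Gamma$ be a path whose two ends are disjoint rays with directions in $\mathcal C$, and suppose $u\le A$ on $\Gamma$, where $A\ge0$. Then $u\le A$ in the component of $\mathbb C\setminus\Gamma$ that contains the remote part of the region between the rays.*

Indeed, $F\to0$ between the rays. If we close $\Gamma$ by a remote vertical segment, a given point of that component has winding number $\pm1$.

For $|t|\le1$, let $\ell_t$ be the horizontal ray at height $t$ from $-\infty$ to its first intersection with $\gamma$. For $0\le t\le1$ put
$$m(t)=\sup_{\ell_t\cup\ell_{-t}}u^+.$$
Let $W_t$ be the component of $\{|\operatorname{Im}s|<t\}\setminus\gamma$ that is unbounded to the left. By (E), $u\le m(t)$ on $W_t$, so $m$ is nondecreasing. Also $m(0)<m(t)$ if $t>0$ and $m(t)>0$, since $u$ has no interior maximum.

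We shall prove that
$$m(1/4)<1/\eta.\tag{5}$$
This is enough. The set $W_{1/4}$ contains a disk of radius $1/5$ that touches $\gamma$, and Lemma 8(a) applies to it with $a'=1$ and $a=\infty$.

Suppose that (5) fails. By (3) and (4), $\eta^{-2}\varepsilon(a)\le1/2$ for all $a\ge1$ when $\delta$ is small. There is then $t_0\in[1/4,1/2]$ such that, with $m_0=m(t_0)\ge1/\eta$,
$$m\big(t_0+\eta^{-2}\varepsilon(a)\big)\le2a\qquad\text{for all }a\ge m_0.\tag{6}$$
To see this, suppose that (6) fails at a point $t$ for some $a$, and take $k$ with $a<2^k\le2a$. Then $t$ lies within $2\eta^{-2}\varepsilon(2^k)$ to the left of $\inf\{t':m(t')\ge2^k\}$. By (4), such points cannot cover $[1/4,1/2]$.

Reflecting in $\mathbb R$ if necessary, assume that $m_0=\sup_{\ell_{t_0}}u$. Put $\theta=\vartheta/4$, and slide the cone
$$V=\{q+xe^{i\varphi}:x\ge0,\ \pi-\theta\le\varphi\le\pi\},\qquad\operatorname{Im}q=t_0,$$
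from the left until it first meets $\gamma$. It does so only on its upper side. Let $b$ be a point of contact and let $h=|b-q|\ge0$. Write
$$p_r=q+re^{i(\pi-\theta/2)},\qquad\rho_r=r\sin(\theta/2),\qquad\Delta_r=D(p_r,\rho_r/2).$$
Note that $D(p_r,\rho_r)\subset V$.

Let $\Gamma_x$ consist of the segment $[b,p_x]$ and the ray $\{p_r:r\ge x\}$. Apply (E) to the path formed by $\ell_0$, a piece of $\gamma$, and $\Gamma_x$. Since $m(0)<m_0$, we obtain:

**(B)** *If $u\le A$ on $\Gamma_x$, then $m_0\le A$, and $u\le A$ at every point that can be joined to $\ell_{t_0}$ without meeting $\ell_0\cup\gamma\cup\Gamma_x$.*

Put $r_0=\varepsilon(m_0)/\eta$. For $r\ge r_0$ define
$$a(r)=\inf\{a\ge m_0:\varepsilon(a)\ge\eta r\}\in[m_0,\infty].$$
Thus $a(r_0)=m_0$, and $\varepsilon\le\eta r$ between $m_0$ and $a(r)$. If $a(r)<\infty$, then $\varepsilon(a(r))=\eta r$, and (6) gives
$$u\le2a(r)\quad\text{on }W_{t_0+r/\eta},\text{ and in particular on }V\cap D(q,r/\eta).\tag{7}$$

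**Claim 9.** *There is $c_0=c_0(\alpha)>0$ such that, for all $r\ge r_0$,*
$$|F-F_{a(r)}|\le e^{-c_0a(r)/\eta}\quad\text{on }\Delta_r\cup\{p_x:x\ge r\}.$$

*Proof of the claim.* For large $r$ we have $a(r)=\infty$, and there is nothing to prove. It therefore suffices to pass from $r$ to $r'=r-\rho_r/10$, assuming that $r'\ge r_0$ and $a':=a(r')<\infty$. Write
$$a=a(r),\quad p=p_r,\quad\rho=\rho_r,\quad S=F_a,\quad S'=F_{a'},\quad\psi=a'/\eta.$$
Then $\nu(a')\rho$ is comparable to $\psi$. By (3),
$$a/a'\ge(r/r')^{\beta/(\beta-1)},$$
which is as large as we wish when $\beta$ is close to $1$. In particular $S'=S_{a'}$.

By (7), $|F|\le e^{2a'}$ on $D(p,\rho)$. Hence $|S|\le e^{3a'}$ on $\Delta_r$. Since $\varepsilon\le\eta r$ between $a'$ and $a$, Lemma 8 applies and gives
$$|(S-S')(p_x)|\le e^{-c\psi}\quad(x\ge r+\rho/2),\qquad|S'|\le e^{C\psi}\ \text{ on }D(p,\rho).\tag{8}$$

We now estimate $F-S'$ on $D(p,0.6\rho)$. Let $n=\lceil C_3\psi\rceil$, with $C_3=C_3(\alpha)$ large. Fix $\xi$ with $|\xi|\le0.2\rho$, and put
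$$TG=\sum_{k<n}\frac{\xi^k}{k!}G^{(k)}.$$
For $s\in D(p,0.45\rho)$ and any entire $G$, Cauchy's estimates give
$$|G(s+\xi)-TG(s)|\le2^{1-n}\sup_{D(p,\rho)}|G|,\qquad|TG(s)|\le4^n\sup_{\Delta_r}|G|.\tag{9}$$

Choose $\beta$ so that $a/a'\ge4C_3/c_0$. Then $c_0a/\eta\ge3n$. Applying (9) to $F$ and to $F-S$, we obtain
$$|F(s+\xi)-TS(s)|\le e^{-\psi},\qquad s\in D(p,0.45\rho).$$
In particular $|TS|\le e^{3a'}$ on this disk.

The spectrum of $TS$ is contained in that of $S$, and $(TS)_{a'}=TS'$. For $|s-p|\le0.4\rho$, apply Lemma 8(b) to $TS$ on $D(s+0.02\rho,0.02\rho)$. It gives
$$|TS(s)-TS'(s)|\le e^{-c\psi}.$$
Finally, (8) and (9) give $|TS'(s)-S'(s+\xi)|\le e^{-\psi}$.

Adding these three estimates, we get $|F-S'|\le e^{-c\psi}$ on $D(p,0.6\rho)$, which contains $\Delta_{r'}$. By (8) and the hypothesis at $r$, the same bound holds at the remaining points $p_x$, $x\ge r'$. Neither this last constant $c$ nor $C_3$ depends on $c_0$, so we may take $c_0=c$. ∎

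For $r\ge r_0$ put
$$M_r=\sup_{p_r+\mathcal C}\log^+|F_{a(r)}|.$$
By (3), $\varepsilon\le\sqrt\eta\,r$ between $\sqrt\eta\,m_0$ and $a(r)$. Claim 9 and Lemma 8(a), with $a'=\sqrt\eta\,m_0$, now yield
$$M_r\le\sup_{\Delta_r}u^++C\sqrt\eta\,m_0,\qquad u(p_x)\le M_r+1\quad(x\ge r).\tag{10}$$
We reach a contradiction in two cases, according to the position of $b$.

### 5.3. Case $h\le2r_0$

Consider the component of $D(b,r_0/(2\eta))\setminus\gamma$ that meets the interior of $V$. It lies in $W_{t_0+r_0/\eta}$, so $u\le2m_0$ there by (7). By Theorem A,
$$u\le C\sqrt\eta\,m_0\quad\text{on }V\cap D(b,4r_0).$$
This set contains $\Delta_{r_0}$ and $[b,p_{r_0}]$. By (10), $u\le C\sqrt\eta\,m_0$ on $\Gamma_{r_0}$. For small $\eta$ this contradicts (B).

### 5.4. Case $h>2r_0$

Put $r=h/2$, and write
$$a=a(r),\quad S=F_a,\quad M=M_r,\quad p=p_h,\quad\rho=\rho_h/4,\quad R_1=|p-b|+\rho.$$
We have $R_1\le\frac58h\theta<h\sin\theta$. Since $\gamma$ has a point at height $t_0$, it leaves $D(b,R_1)$.

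Points of $\overline D(b,R_1)$ lie at least $0.4h$ to the left of $p_r$, and their heights differ from that of $p_r$ by at most $2h\theta$. So this disk lies in the interior of $p_r+\mathcal C$, and $|S|\le e^M$ on it.

Let $U$ be the component of $D(b,|p-b|)\setminus\gamma$ that meets the interior of $V$.

**Claim 10.** $u\le M+1$ *on* $U$.

Assume the claim. Together with (10), it gives $u\le M+1$ on $\Gamma_h$. By (B), $m_0\le M+1$, and $u\le M+1$ on the open triangle with vertices $q$, $b$ and $q-h$.

By Theorem A applied in $U$, we have $u\le(M+1)/2$ on the part of this triangle within distance $|p-b|/16$ of $b$. The triangle has a fixed shape and contains $\overline{\Delta_r}$. The two-constants theorem therefore gives $u\le(1-c)(M+1)$ on $\Delta_r$. Substituting in (10),
$$m_0\le M+1\le C(1+\sqrt\eta\,m_0).$$
Since $m_0\ge1/\eta$, this is false for small $\eta$. This proves (5), and with it Proposition 6.

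*Proof of the claim.* If $a=\infty$, then $S=F$ and the claim is clear. Let $a<\infty$.

By (7) and (10), $|F-S|\le e^{4a}$ on $V\cap(p_r+\mathcal C)\cap D(q,2h)$. This convex set has a fixed shape. Its interior contains $\overline D(p,\rho)$ and a disk inside $\Delta_r$. Claim 9 and the two-constants theorem give
$$|F-S|\le e^{-\psi}\ \text{ on }D(p,\rho),\qquad\text{where }\psi=ca/\eta.$$

Put $\sigma_n=\rho/(8n^2)$ and $R_{n+1}=R_n-4\sigma_n$, so that $R_n>|p-b|$ for all $n$. Let $U_n\supset U$ be the component of $D(b,R_n)\setminus\gamma$ that meets the interior of $V$, and let $A_n=\sup_{U_n}u$. By (7), $A_1\le2a$.

Suppose that $A_n>M+1$ for every $n$. Then
$$g=2A_n-\log|F-S|$$
is superharmonic and nonnegative on $U_n$.

Let $z_n$ be the point at distance $R_n-2\sigma_n$ from $b$ on the half-line from $b$ through $p$. Then $D(z_n,2\sigma_n)\subset D(p,\rho)$. Starting at $z_n$, move in each direction along the circle centered at $b$, until the distance to $\gamma$ first equals $\sigma_n$. This happens because the circle meets $\gamma$. Join each stopping point to a nearest point of $\gamma$ by a segment. Call the resulting path $X_n$.

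The disks of radius $\sigma_n$ centered on the circular part of $X_n$ lie in $U_n$. If $g\ge H$ on the concentric half of such a disk, then
$$g\ge H\,\frac{\log(\sigma_n/\varrho)}{\log2}$$
at distance $\varrho\in[\sigma_n/2,\sigma_n)$ from its center. We start with $g\geq\psi$ near $z_n$, and use at most $Cn^2$ steps of length $\sigma_n/4$. With $\psi_n=\psi e^{-Cn^2}$, we obtain:

- $g\ge\psi_n$ on the circular part of $X_n$;
- $g\ge x\psi_n$ on each final segment, at distance $x\sigma_n$ from its endpoint on $\gamma$.

Where $g\ge2A_n$, we have $|F-S|\le1$, and hence $u\le M+1$. If $2A_n\le\psi_n$, the other points of $X_n$ lie on the final segments and have $x<2A_n/\psi_n$. Theorem A, in the disk of radius $\sigma_n$ about the endpoint, gives at those points
$$u\le2A_n\sqrt{2A_n/\psi_n}.\tag{11}$$
If $2A_n>\psi_n$, then (11) holds trivially on all of $X_n$.

Close $X_n$ with a piece of $\gamma$. Follow the half-line from $b$ through $p$ as far as $\partial D(b,R_1)$, and then continue horizontally to the left. Apart from $b$, this route stays in the interior of $V$. It does not re-enter $D(b,R_1)$, because $\operatorname{Re}(p-b)<0$. It therefore crosses the closed curve exactly once, transversally, at $z_n$. It follows that the closed curve has winding number $\pm1$ on $U_{n+1}$.

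Since $A_{n+1}>M+1$, the maximum principle and (11) give
$$\frac{A_{n+1}}\psi\le e^{Cn^2}\Big(\frac{A_n}\psi\Big)^{3/2}.$$
Now $A_1/\psi\le C\eta$ and $\sum n^2(2/3)^n<\infty$. For small $\eta$ this forces $A_n\to0$, which contradicts $A_n>M+1$. Hence $A_n\le M+1$ for some $n$, and the claim follows. ∎
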